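\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BA}{\mathbb A}\nc{\BC}{\mathbb C}\nc{\BP}{\mathbb P}\nc{\BK}{\mathbb K}
\nc{\fg}{\mathfrak g}\nc{\fl}{\mathfrak l}\nc{\fu}{\mathfrak u}
\nc{\fn}{\mathfrak n}\nc{\fs}{\mathfrak s}\nc{\ft}{\mathfrak t}
\nc{\CU}{\mathcal U}\nc{\tU}{\widetilde{\mathcal U}{}}
\nc{\CA}{\mathcal A}\nc{\CC}{\mathcal C}\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}
\nc{\CG}{\mathcal G}\nc{\CK}{\mathcal K}\nc{\CP}{\mathcal P}\nc{\CW}{\mathcal W}
\nc{\CX}{\mathcal X}
\nc{\bM}{\mathbf M}\nc{\bH}{\mathbf H}
\nc{\sE}{\mathsf E}\nc{\sF}{\mathsf F}\nc{\sH}{\mathsf H}\nc{\sN}{\mathsf N}
\nc{\sR}{\mathsf R}\nc{\sV}{\mathsf V}\nc{\sfc}{\mathsf c}
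\nc{\IC}{\on{IC}}\nc{\IH}{\on{IH}}\nc{\Bun}{\on{Bun}}\nc{\Gr}{\on{Gr}}
\nc{\Sym}{\on{Sym}}\nc{\Hom}{\on{Hom}}\nc{\Ext}{\on{Ext}}\nc{\gr}{\on{gr}}
\nc{\Wh}{\mathrm{Wh}}\nc{\aff}{\mathrm{aff}}
\nc{\pD}[1]{{}^pD^{\leq #1}}

\begin{document}

\title[$W$-algebras and parabolic Uhlenbeck spaces]{$W$-algebras and equivariant intersection cohomology of parabolic Uhlenbeck spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an almost simple simply connected group and let $P$ be any parabolic subgroup of $G$. We construct an action of an affine $W$-algebra on the equivariant intersection cohomology of the Uhlenbeck spaces of $G$-bundles on the plane with a reduction to $P$ along a line. No equivariant parameter is inverted: the cohomology with compact support is the universal Verma module, and the ordinary cohomology is its dual. The existence of such an action was posed as a problem by Braverman, Finkelberg and Nakajima, who treated the case where $G$ is simply laced and $P=G$. As an application, we express the characters of the irreducible highest weight modules and of all Jantzen layers, at every level, in terms of hyperbolic restriction.
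\end{abstract}
\maketitle

\section{Introduction and statements of the results}

\subsection{Notations and overview}
Let $G$ be an almost simple simply connected complex group and $P\subset G$ a standard parabolic subgroup; $P=G$ is allowed. Let $G_\aff$ be the affine Kac-Moody group of $G$, with Cartan torus $T$ and set of Dynkin vertices $I$. The choice of $P$ gives a subset $J\subset I$, not containing the affine vertex, and a finite-dimensional Levi subgroup $T\subset L\subset G_\aff$.

We write $\fg$ for the affine Lie algebra Langlands dual to $G_\aff$. It is twisted unless $G$ is simply laced. Its simple roots $\alpha_i$ and its Weyl vector $\rho$ lie in $\ft=\on{Lie}T$; its raising generators are $e_i$ and its invariant form is $(\,,\,)$. The set $J$ defines a decomposition $\fg=\fu_-\oplus\fl\oplus\fu$, where $\fl$ is dual to $L$. To a vector of weight $-\sum_In_i\alpha_i$ in $\fg$ we assign the {\em charge} $\sum_{i\notin J}n_i\alpha_i$ and the {\em degree} $2+2\sum_In_i$. The charges of $\fu_-$ lie in $\Theta=\bigoplus_{i\notin J}\mathbb N\alpha_i$ and are called positive. The component $V_i\subset\fu_-$ of charge $\alpha_i$ is an irreducible $\fl$-module. The $V_i$ generate $\fu_-$, and their duals $V_i^*\subset\fu$ generate $\fu$.

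Braverman and Finkelberg \cite{BF} related the equivariant costalks of IC sheaves on slices in the affine Grassmannian to the dynamical Weyl group, and proposed an extension to $G_\aff$. The equivariant parameter $a$ enters their answer as the highest weight $-a-\hbar\rho$. Ginzburg and Riche \cite{GR} explained this by describing the costalks in terms of universal Verma modules. The simplest slices for $G_\aff$ are the Uhlenbeck spaces, and for them the AGT correspondence \cite{AGT} predicts Verma modules over a $W$-algebra. This was proved in type $A$ in \cite{MO}, \cite{SV}, and for simply laced $G$, without localization, in \cite{BFN}. For the other groups a twisted sector should appear \cite{KMST}.

If the bundles are given a reduction to $P$ along a line, the expected algebra is the $W$-algebra of the principal nilpotent element of $\fl$; see \cite{BFFR}, \cite{KT} and the open problems in the introduction of \cite{BFN}. For a Borel subgroup this is a theorem of Braverman \cite{B} on localized cohomology. For intermediate $P$ there are partial results in type $A$, see \cite{Ne}, \cite{CDM}. The purpose of this paper is to construct the action for all $G$ and $P$, without localization.

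\subsection{Parabolic Uhlenbeck spaces}\label{spaces}
For $\theta\in\Theta$ let $\Bun^\theta$ be the moduli space of $G$-bundles on $\BP^1\times\BP^1$ of degree $\theta$, trivialized at infinity and reduced to $P$ along $\BP^1\times0$. Let $\CU^\theta\supset\Bun^\theta$ be the parabolic Uhlenbeck space of \cite{BFG}. The group $L\times\BC^*$ acts on it. The factor $\BC^*$ dilates the first axis, with weight $\hbar=\varepsilon_1$. The factor $L$ changes the trivialization and dilates the second axis, with weight $\varepsilon_2$. The variety $\CU^\theta$ is affine, and a one-parameter subgroup $\eta$ of $T\times\BC^*$, independent of $\theta$, contracts it to a point $o$. Put
$$
Z=H^\bullet_{L\times\BC^*}(pt)=\BC[\ft]^{W_L}[\hbar],\quad
\bH^\theta=\IH^\bullet_{L\times\BC^*}(\CU^\theta),\quad
\bH_c^\theta=\IH^\bullet_{L\times\BC^*,c}(\CU^\theta).
$$
Thus $\bH^\theta$ and $\bH^\theta_c$ are the equivariant stalk and costalk at $o$. We have the unit class $1^\theta\in\bH^\theta$, of degree $0$, and the integral $\int:\bH^\theta_c\to Z$.

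\subsection{The $W$-algebra and its Verma module}\label{walg}
Let $(e,h,f)$ be the principal $\mathfrak{sl}_2$-triple of $\fl$ with $e=\sum_Je_j$. We write $\fg(j)$ for the eigenspaces of $\on{ad}h$, and a superscript $f$ for the centralizer of $f$. Put $\fn=\fg(\geq1)$, $\chi=-(f,\cdot)$ and $\bar x=x-\chi(x)$. Let $U_\hbar$ denote the enveloping algebra with relations $xy-yx=\hbar[x,y]$, where $\deg\hbar=2$. We identify the center of $U_\hbar(\fl)$ with $Z$ by evaluating at the highest weight $-a-\hbar\rho$, $a\in\ft$.

Let $\Wh$ be the $U_\hbar(\fl)$-module generated by a vector $v$ subject to $\bar xv=0$ for $x\in\fn\cap\fl$. Let $N$ be the $U_\hbar(\fg)$-module induced from $\Wh$ via $\fl\oplus\fu$, and let $N^\vee$ be the graded module coinduced via $\fl\oplus\fu_-$. So
$$
N\cong\Sym(\fu_-)\otimes\Wh,\qquad N^\vee\cong\Sym(\fu)^*\otimes\Wh ,
$$
where $*$ is the graded dual, and there is a canonical map $N\to N^\vee$. The ring $Z$ acts on both modules through $\Wh$. This action commutes with $\fg$, and we write it on the right.

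Choose a basis $x_b$ of $\fn$ consisting of root vectors. Introduce odd ghosts $\varphi_b,\varphi^b$, and even neutral generators $\Phi_b$ for $x_b\in\fg(1)$ (for the other $b$ put $\Phi_b=0$). Their nonzero brackets are $[\varphi_b,\varphi^b]=\hbar$ and $[\Phi_b,\Phi_c]=-\hbar\chi([x_b,x_c])$. We give $\varphi_b$ and $\Phi_b$ the charge and degree of $x_b$, and $\varphi^b$ the opposite charge and the degree $2-\deg x_b$. Let $\sF$ be the Fock module whose vacuum is killed by the generators of negative charge and by the $\varphi_b$ with $x_b\in\fl$. Let $\sF^\vee\subset\sF[\hbar^{-1}]$ be the lattice obtained by dividing the generators of positive charge by $\hbar$. The BRST operator
$$
Q=\sum\varphi^b(\bar x_b+\Phi_b)-\tfrac12\sum\gamma_{bc}^{\,k}\,\varphi^b\varphi^c\varphi_k,
\qquad [x_b,x_c]=\sum\gamma_{bc}^{\,k}x_k,
$$
acts on $C=N\otimes_{\BC[\hbar]}\sF$ and on $C^\vee=N^\vee\otimes_{\BC[\hbar]}\sF^\vee$, and is divisible by $\hbar$ on both (see Section~\ref{prlem}). We denote the cohomology of $d=Q/\hbar$ by $\bM=\bigoplus\bM_\theta$ and $\bM^\vee=\bigoplus\bM^\vee_\theta$, where $\theta$ is the charge.

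Write $\fg=\bigoplus_n\fs_nt^n\oplus\BC K\oplus\BC\mathbf d$. Here $\fs$ is simple and simply laced, and $\fs_n$ is the $e^{2\pi in}$-eigenspace of a diagram automorphism $\sigma$. Let $\CW$ be the $W$-algebra of $(\fs,f)$, see \cite{KRW}. We use its form over $\BC[\hbar,K]$, in which all brackets are multiplied by $\hbar$ and the level is $k=K/\hbar$. It is freely generated by fields $W^y$, $y\in\fs^f$ (see Section~\ref{prlem}).

The complexes $C$ and $C^\vee$ are modules over the BRST vertex algebra, twisted by $\sigma\exp(\pi i\on{ad}h)$; this is the Ramond sector of \cite{KW2}. The current of $y\in\fs(j)$ is $\sum(yt^n)z^{-n-1+j/2}-\frac12(h,y)Kz^{-1}$, and the other fields are expanded likewise. Hence $\bM$ and $\bM^\vee$ are twisted $\CW$-modules, of level given by $k+h^\vee_\fs=-\varepsilon_2/\varepsilon_1$. For $x=yt^n\in\fg^f$ we write $W(x)$ for the corresponding mode of $W^y$. It has the charge and degree of $x$.

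\begin{Lem}\label{pbw}
(a) We have $\bM_0=\bM_0^\vee=vZ$. The modes $W(x)$ of charge $0$ act on $v$ by free generators of $Z$ over $\BC[\hbar,K,\mathbf d]$.

(b) The ordered monomials in the $W(x)$, for $x$ in a basis of $\fu_-^f$, applied to $v$, form a $Z$-basis of $\bM$.

(c) The $Z$-module $\bM^\vee_\theta$ is free. The ordered monomials of charge $-\theta$ in the $W(x)$, for $x$ in a basis of $\fu^f$, form a basis of $\Hom_Z(\bM^\vee_\theta,\bM^\vee_0)$.
\end{Lem}

In other words, $\bM$ is the universal Verma module over $\CW$ and $\bM^\vee$ is the dual Verma module. (For finite $W$-algebras the passage from Whittaker modules to Verma modules goes back to \cite{BGK}, \cite{Lo}.) Here is our main result.

\begin{Thm}\label{main}
For all $G$, $P$ and $\theta$ there are canonical isomorphisms of graded $Z$-modules
$$
\bH_c^\theta\cong\bM_\theta,\qquad\bH^\theta\cong\bM^\vee_\theta
$$
with the following properties.

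(a) They identify the natural map $\bH^\theta_c\to\bH^\theta$ with the canonical map $\bM_\theta\to\bM_\theta^\vee$.

(b) Embed $\CU^\theta$ into $\CU^{\theta+\beta}$ by adding a defect at the origin. Then every $W(x)$ acts on $\bigoplus\bH^\theta_c$ and $\bigoplus\bH^\theta$ through equivariant morphisms between shifts of the sheaves $\IC(\CU^\theta)$.

(c) The unit classes form a Whittaker vector: $W(e_i)1^\theta=1^{\theta-\alpha_i}$ for $i\notin J$, and $W(x)1^\theta=0$ for $x$ in the other homogeneous components of $\fu^f$. Dually, $\int W(f_i')m=\int m$ for suitable lowest weight vectors $f'_i\in V_i$, and $\int W(x)m=0$ for $x$ in the other homogeneous components of $\fu_-^f$.
\end{Thm}

The isomorphisms are characterized in Section~\ref{prmain}. By Poincar\'e duality and Lemma~\ref{pbw}(c), the transposed operators make $\bigoplus\bH_c^\theta$ a right Verma module, and (a) says that the intersection form is the Shapovalov pairing of the right and the left Verma modules. We do not discuss anti-involutions of $\CW$. Nor do we compare our action with that of \cite{BFN} in the cases where both are defined.

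\subsection{Organization of the paper}
Section~\ref{proofs} contains the proofs. We first work on the enhanced Uhlenbeck spaces of \cite{BFG}. There $\fg$ itself acts, through morphisms between IC sheaves and their Hecke transforms, and the cohomology gives $N$ and $N^\vee$. For a Borel subgroup this construction is due to \cite{FFKM} and \cite{B}; we combine it with the Kostant--Whittaker description \cite{BeF} of the cohomology of spherical sheaves. We then show that the BRST differential and a contracting homotopy are induced by morphisms of sheaves on $\CU^\theta$. The theorem follows because $\IC(\CU^\theta)$ has only scalar endomorphisms.

In Section~\ref{simple} we specialize the equivariant parameters and obtain the character formula.

\section{Proofs}\label{proofs}

\subsection{Proof of Lemma~\ref{pbw}}\label{prlem}
By \cite[Theorem 4.1]{KW1}, the $W$-algebra is the cohomology of the vertex subalgebra generated by the fields $\Phi_b,\varphi^b$ and the dressed currents $J^y$, $y\in\fs(\leq0)$. Here $J^y-y$ is quadratic in the ghosts. This subcomplex is defined over $\BC[\hbar,K]$, and $\CW$ is by definition its cohomology over that ring. It is graded and free of finite rank in each conformal weight. Modulo $(\hbar,K)$ it is a free commutative dg-algebra, whose linear part has cohomology $\fs^f[\partial]$, in ghost number $0$. Hence its cohomology lies in ghost number $0$, and the generators lift. So $\CW$ is freely generated by homogeneous cocycles $W^y$ such that every term of $W^y-J^y$ contains either two fields, or a field and one of $\hbar,K$. We choose them compatibly with $\sigma$ and with the center of $\fl$.

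Let $\CA$ be the $\BC[\hbar]$-algebra with generators $\bar x$ $(x\in\fg)$, $\varphi_b,\varphi^b,\Phi_b$. Call the generators of positive charge {\em creators}. Call those of negative charge, together with $\bar x_b$ and $\varphi_b$ for $x_b\in\fl$, {\em annihilators}. The annihilators kill the generator $v$ of $C$, so they are divisible by $\hbar$ on $C$. Dually, on $C^\vee$ the creators are divisible by $\hbar$, and so are the annihilators of charge $0$. Each term of $Q$ is a product of supercommuting generators, and it contains either an annihilator of charge $0$, or both a creator and an annihilator. So $d=Q/\hbar$ is defined on $C$ and $C^\vee$.

Give $\CA$ the decreasing filtration in which the generators have order $1$ and $\hbar$ has order $2$. It induces a filtration on $C=\CA v$. An element $m\in C^\vee$ has order $\geq k$ if, for every $u\in\CA$ of order $\geq l$, the charge $0$ component of $um$ has order $\geq k+l$ in $C^\vee_0=C_0$. These filtrations are finite on each piece of fixed charge and degree, since such pieces are finite-dimensional.

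In $\gr\CA$ we have $[\bar x,\bar y]=\hbar\chi([x,y])$. Thus $\gr\CA$ is the tensor product of $\Sym(\fg^f)$ and the Weyl--Clifford algebra of the nondegenerate space $\sE$ spanned by $[e,\fg]$ and the $\varphi_b,\varphi^b,\Phi_b$. The annihilators in $\sE$ span a Lagrangian subspace; let $\sV$ be its homogeneous complement. The PBW theorem gives
$$
\gr C=\Sym(\fu_-^f\oplus\fl^f)\otimes\mathsf B,\qquad
\gr C^\vee=\Sym(\fu^f)^*\otimes\Sym(\fl^f)\otimes\mathsf B^\vee .
$$
Here $\mathsf B=\Sym(\sV)[\hbar]$, and $\mathsf B^\vee$ is obtained from $\mathsf B$ by dividing the creators by $\hbar$.

The symbol of $Q$ is $\sum\varphi^b(\bar x_b+\Phi_b)$. Its bracket makes $\sE$ into a complex
$$
\fn\longrightarrow[e,\fg]\oplus\fg(1)\longrightarrow\fn^* .
$$
This complex is acyclic, because $\on{ad}f$ maps $[e,\fg]\cap\fg(\leq1)$ isomorphically onto $\fg(\leq-1)=\fn^*$. The annihilators form an acyclic subcomplex, so the quotient $\sV$ is acyclic too. Choose a homogeneous contracting homotopy of $\sV$ and write it as $\hbar^{-1}\sum u_kb_k$, where $u_k\in\sV$ and $b_k$ is an annihilator of the opposite charge. The same formula defines an operator $s$ on $C$ and on $C^\vee$. Put
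$$
\Box=ds+sd .
$$
It preserves charge, degree and the filtration, and it commutes with $d$ and $Z$. Its symbol is the operator which counts the factors from $\sV$.

Let $\on{pr}$ be the projector onto the generalized kernel of $\Box$. On the complementary summand $\Box$ is invertible, so that summand is acyclic. The associated graded of the image of $\on{pr}$ is $\Sym(\fu^f_-\oplus\fl^f)[\hbar]$ for $C$, and $\Sym(\fu^f)^*\otimes\Sym(\fl^f)[\hbar]$ for $C^\vee$. Both lie in ghost number $0$. Hence
\begin{equation}\label{harmonic}
\bM=\on{pr}C,\qquad\bM^\vee=\on{pr}C^\vee .
\end{equation}
By the first paragraph, $W(x)$ has order $1$ and symbol $x$. By Kostant's theorem, the generators of $Z$ over $\BC[\hbar]$ have order $1$ and their symbols form a basis of $\fl^f$. So (a), (b) and (c) hold on the associated graded modules, and the lemma follows.

\subsection{The Satake functor}\label{satake}
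We view $\Gr_L$ as the space of modifications of an $L$-bundle at a point. The modification $t^\nu$ raises the degree by $\nu$ and replaces the equivariant parameter $a$ by $a+\hbar\nu$. We normalize the Satake functor $S$ so that the irreducible $\fl$-module with extreme weight $-\nu$ goes to the IC sheaf of the orbit of $t^\nu$. For $\beta=\sum\beta_i\alpha_i$ let $X_\beta$ be the support of $S(\bigotimes V_i^{\otimes\beta_i})$, and put $X_i=X_{\alpha_i}$. IC sheaves are perverse, but cohomological degrees, and the signs in commutativity constraints, are those of $\IC[-\dim]$.

The cohomology $\kappa(V)=H^\bullet_{L[[t]]\rtimes\BC^*}(S(V))$ is a $Z$-bimodule, free on either side. The left action comes from the modified bundle and the right action from the original one. By \cite[Theorems 2 and 5]{BeF}, $\kappa(V)$ is the space of Whittaker vectors in $V\otimes\Wh$, where $x\in\fl$ acts by $\hbar x\otimes1+1\otimes x$. (The central torus of $L$, and the central shift between $\rho$ and $\rho_\fl$, do not affect this statement.) Equivalently, there are isomorphisms
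\begin{equation}\label{kw}
\Wh\otimes_Z\kappa(V)\cong V\otimes\Wh ,
\end{equation}
functorial in $V$ and compatible with tensor products. We fix $S(V_i)\cong\IC(X_i)$ so that $v\otimes1$ corresponds to $y\otimes v$, where $y\in V_i$ is the highest weight vector with $(y,e_i)=1$. Recall also from \cite{Ko} that $\Wh$ is free over $Z$. Once $\hbar$ is inverted, $\Wh\otimes_Z-$ is an equivalence onto the category of $\fl$-modules on which the $\bar x$, $x\in\fn\cap\fl$, are locally nilpotent.

Let $\sfc\in Z$ be the function $(a,a)/2$. For any $U_\hbar(\fl)$-module $X$ we have on $V_i\otimes X$
\begin{equation}\label{casimir}
\sfc-1\otimes\sfc=\hbar\Omega,\qquad\Omega(y\otimes m)=\sum[u_k,y]\otimes u^km ,
\end{equation}
where $u_k,u^k$ are dual bases of $\fl$. Indeed, the difference of the two sides is the scalar $\frac12\hbar^2((\rho-\alpha_i,\rho-\alpha_i)-(\rho,\rho))=0$.

\subsection{The enhanced spaces}\label{enh}
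We shall use the following results of \cite[Sections 9, 10 and 16]{BFG}.

(U1) $\Bun^\theta$ is the space of based maps of degree $\theta$ from $\BP^1$ to Kashiwara's flag scheme $\CX$ of type $J$. (We take the tangent weights at the base point to be positive roots.) It is a smooth open subset of the irreducible {\em enhanced} Uhlenbeck space $\tU^\theta$, of dimension $\sum\theta_i(\dim X_i+2)$. There is a proper map $r:\tU^\theta\to\CU^\theta$ which is an isomorphism over $\Bun^\theta$. The pullback of the tautological $L$-bundle of $\CX$ extends to a bundle $\CE$ on $\BP^1\times\tU^\theta$.

(U2) There is an $L$-invariant map $\pi$ from $\tU^\theta$ to the space of colored divisors of degree $\theta$ on $\BA^1$, and $\CE_p$ is trivialized outside $\pi(p)$. Over pairs of disjoint divisors, $\tU^{\theta+\theta'}$ factorizes as $\tU^\theta\times\tU^{\theta'}$, and $\CE$ is obtained by gluing.

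(U3) A point of $\CU^\theta$ consists of a point of some $\Bun^{\theta'}$ and finitely many distinct points of $\BA^2$, its {\em defects}, with nonzero labels in $\Theta$ which add up to $\theta-\theta'$. Off the line $\BA^1\times0$ the labels are multiples of the imaginary root. The abscissae of the defects form a subdivisor of $\pi$, which is upper semicontinuous. Fixing the labels on and off the line gives a stratification. Over a stratum, $r$ is a fibration with fiber $\prod X_\beta$, with one factor for each defect on the line; it parametrizes the modifications of the $L$-bundle there. Adding a defect on the line is a finite map $\on{add}:\BA^1\times\CU^{\theta-\beta}\to\CU^\theta$. These maps and their iterates are covered by proper maps which modify $\CE$ at the moving points, compatibly with (U2).

(U4) Put $\IC^\theta=\IC(\tU^\theta)$. Over a stratum it is locally the external product of $\BC[\dim\Bun^{\theta'}]$ with one factor for each defect. A defect $\beta$ on the line contributes $\bigoplus_nS(\Sym^n(\fu_-)_\beta)[2n]$. A defect off the line contributes the IC stalk at the vertex of an ordinary Uhlenbeck space. The stalk of $\IC(\CU^\theta)$ at $o$ has dimension $\dim\Sym(\fu_-^f)_\theta$.

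By contraction and Poincar\'e duality, (U4) gives isomorphisms of graded vector spaces
\begin{equation}\label{betti}
\IH^\bullet(\tU^\theta)\cong\Sym(\fu)^*_\theta,\qquad\IH_c^\bullet(\tU^\theta)\cong\Sym(\fu_-)_\theta .
\end{equation}
These spaces are even, and they contain the cohomology of $\CU^\theta$ as a summand. So all the equivariant groups are free over $Z$. By the localization theorem, forgetting the support is injective and becomes bijective over $\BK=\on{Frac}Z$.

From now on $H$ and $H_c$ denote $L\times\BC^*$-equivariant cohomology. For a complex on $\tU^\theta$ these are $Z$-bimodules. The right action is the usual one, given by the characteristic classes of $\CE$ at $\infty$. The left action is given by the characteristic classes of $\CE$ at $0$.

\subsection{Hecke functors}\label{hecke}
Let $V$ be a tensor product of modules $V_i$, of charge $\beta$. Let $B_\beta\to\BA^1\times\tU^{\theta-\beta}$ be the bundle with fiber $X_\beta$ which parametrizes the modifications of $\CE_{p'}$ at $z$, for $(z,p')$ in the base. By (U3) it has a proper map to $\BA^1\times\tU^\theta$, whose image $D_\beta$ is finite over $\tU^\theta$. For a complex $\CK$ on $\tU^{\theta-\beta}$ let $\sH_V\CK$ be the direct image on $D_\beta$ of the twisted product $S(V)\,\widetilde\boxtimes\,(\BC_{\BA^1}[1]\boxtimes\CK)$. Let $V\star\CK$ be its direct image on $\tU^\theta$.

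By the Leray--Hirsch theorem, a right basis of $\kappa(V)$ identifies $r_*(V\star\CK)$ with a sum of shifts of $\on{add}_*(\BC_{\BA^1}\boxtimes r_*\CK)$. Since $H_c(\BA^1)=\hbar H(\BA^1)$, we get
\begin{equation}\label{lh}
H(V\star\CK)=\kappa(V)\otimes_ZH(\CK),\qquad H_c(V\star\CK)=\hbar\,\kappa(V)\otimes_ZH_c(\CK).
\end{equation}
Fusion gives an isomorphism $\tau:\sH_V\sH_{V'}\cong\sH_{V'}\sH_V$ of families over $\BA^2$. These families are locally acyclic, and on the diagonal $\tau$ is the flip $V\otimes V'\to V'\otimes V$.

Call a point of $B_\beta$ {\em free} if $z$ is not the abscissa of a defect of $p'$, and {\em disjoint} if $z\notin\pi(p')$. Both conditions are open and depend only on the image in $D_\beta$. The map $B_\beta\to D_\beta$ is bijective over the free locus. For two moving points, disjointness also requires $z\neq z'$.

\begin{Lem}\label{est}
(a) On the locus of points with at least $n$ defects, $\IC^\theta$ lies in $\pD{-n}$.

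(b) On the non-free locus, $\sH_V\IC^{\theta-\beta}$ lies in $\pD{-2}$, and so does the twisted product on $B_\beta$.

(c) The complexes $\sH_V\IC$ and $\sH_V\sH_{V'}\IC$ are perverse, and they are intermediate extensions from the disjoint locus.
\end{Lem}

\begin{proof}
By (U4) each defect lowers the perverse degree by at least one, which is (a). The non-free part of $\BA^1\times\tU^{\theta-\beta}$ is finite over the locus with at least one defect, so $\BC[1]\boxtimes\IC$ lies in $\pD{-2}$ there. Over each stratum the map $B_\beta\to D_\beta$ is either injective or a family of convolution maps $X_\gamma\widetilde\times X_\beta\to X_{\gamma+\beta}$. Convolution of spherical sheaves is $t$-exact, and (b) follows. For two points the same argument gives $\pD{-1}$ wherever they meet each other or the abscissa of a defect. Elsewhere the complexes are twisted products. They are self-dual, so (c) follows.
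\end{proof}

\subsection{The boundary}\label{boundary}
Write $B_i,D_i$ for $B_{\alpha_i},D_{\alpha_i}$, and let $\partial_i\subset\tU^\theta$ be the image of $D_i$. By Lemma~\ref{est},
$$
\sH_{V_i}\IC^{\theta-\alpha_i}=\IC(D_i),\qquad V_i\star\IC^{\theta-\alpha_i}=\IC(\partial_i).
$$
A defect $\beta$ on the line has codimension $2\sum\beta_i-1$ in $\tU^\theta$, and a defect off the line has codimension at least $2$. So the $\partial_i$ are the only divisors outside $\Bun^\theta$. By (U4), $\tU^\theta$ is unibranch at the generic point of $\partial_i$, hence topologically smooth there.

There is a unique morphism
$$
E_i:\IC^\theta\to V_i\star\IC^{\theta-\alpha_i}[1]
$$
which is the restriction map at that point (cf.\ \cite{BBFGK}). Indeed, $\IC^\theta|_{\partial_i}[-1]$ lies in $\pD0$ and has weights $\leq\dim\partial_i$. The top weight quotient of its ${}^pH^0$ is semisimple and contains $\IC(\partial_i)$ once. The Verdier dual $E_i^\vee$ is generically the Gysin map.

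Put $\omega^\theta=\int_{\BP^1}\sfc(\CE)\in H^2(\tU^\theta)$. Then $\hbar\omega^\theta=\sfc(\CE_0)-\sfc(\CE_\infty)$.

\begin{Lem}\label{bdry}
There are nonzero numbers $m_i$, independent of $\theta$, such that the morphisms $F_i=m_iE_i^\vee$ satisfy $\sum_iF_i(1)=\omega^\theta\cdot1$ in $H(\IC^\theta)$.
\end{Lem}

\begin{proof}
The scheme $\CX$ is paved by cells of finite codimension with nonzero normal weights, so equivariant classes on it are determined by their restrictions to the $T$-fixed points. As $\sfc$ is invariant under the affine Weyl group, the class it defines on $\CX$ is constant. Hence $\omega^\theta$ vanishes on $\Bun^\theta$. So on the smooth locus $Y$ of the normalization of $\tU^\theta$ we have $\omega^\theta=\sum m_i(\theta)[\partial_i]$.

Take a generic point of $Y$ with $\theta_i$ defects of label $\alpha_i$ on the line, for every $i$. It is fixed by the connected center of $L$. By (U2), $\theta_i$ transversal branches of $\partial_i$ pass through it, and their normal weight $\nu_i$ under this center does not depend on $\theta$. Restricting our equality to the point gives
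$$
\sum\theta_i(\alpha_i,\cdot)=\sum\theta_im_i(\theta)\nu_i
$$
on the center of $\on{Lie}L$. The case $\theta=\alpha_i$ gives $(\alpha_i,\cdot)=m_i(\alpha_i)\nu_i$. These forms are linearly independent, so $m_i(\theta)=m_i(\alpha_i)\neq0$ whenever $\theta_i>0$. Finally, $\IH^2\to H^2(Y)$ is injective, since a stratum of codimension $c\geq2$ contributes to the kernel only in degrees greater than $c$.
\end{proof}

Let $\omega_i\in H^2(B_i)$ be the difference of the pullbacks of $\omega^\theta$ and $\omega^{\theta-\alpha_i}$.

\begin{Prop}\label{rel}
As morphisms $V_j\star\IC^{\theta-\alpha_j}\to V_i\star\IC^{\theta-\alpha_i}[2]$ we have
$$
E_iF_j=(V_i\star F_j)\,\tau\,(V_j\star E_i)+\delta_{ij}\,\omega_i .
$$
\end{Prop}

\begin{proof}
Put $\Xi=E_iF_j-(V_i\star F_j)\tau(V_j\star E_i)$. Let $D=\{(z_i,z_j,p)\}$ be the fiber product of $D_i$ and $D_j$ over $\tU^\theta$, with finite projections $q_i,q_j$. By base change, $\Xi$ is an element of
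$$
\Hom\big(q_j^*\IC(D_j),\,q_i^!\IC(D_i)[2]\big).
$$
A locally closed subset of $D$ contributes nothing to this group if the restrictions of $q_j^*\IC(D_j)$ and $q_i^*\IC(D_i)$ to it lie in $\pD{-m}$ and $\pD{-m'}$ with $m+m'\geq3$.

If $z_j$ is not free, then $m\geq2$ by Lemma~\ref{est}(b). Also $m'\geq1$, because the total defect of $p$ is not $\alpha_i$, so that $(z_i,p)$ lies in a nowhere dense subset of $D_i$. The same applies with $i$ and $j$ exchanged. If both points are free and distinct and $p$ has a third defect, then $m,m'\geq2$ by Lemma~\ref{est}(a). So $\Xi$ is determined by its restrictions to two open subsets:
\begin{itemize}
\item $D'$, where $z_i\neq z_j$ are free and $p$ has no other defect;
\item $D''$, where $z_i=z_j$ is free, which forces $i=j$.
\end{itemize}

By (U3), $D'$ is irreducible. By (U4), both $q_j^*\IC(D_j)[-1]$ and $q_i^!\IC(D_i)[1]$ restrict to its IC sheaf. At its generic point the two branches of the boundary are transversal, by (U2), and restriction to one of them commutes with the Gysin map of the other. So $\Xi|_{D'}=0$. This settles the case $i\neq j$.

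Let $i=j$. Then $D''$ is the free locus of $B_i$. By Lemma~\ref{est}(b), the complement of that locus contributes to $\Ext^\bullet(\IC(B_i),\IC(B_i))$ only in degrees $\geq4$. So $\Xi|_{D''}$ extends uniquely to an element $\Delta\in\Ext^2(\IC(B_i),\IC(B_i))$. The direct image of $\Delta$ is supported on the diagonal of $D$, hence it equals $\Xi$. It remains to show that $\Delta=\omega_i$.

Apply $E_i$ to Lemma~\ref{bdry}, and use $E_i(1)=1$ and the same lemma for $\theta-\alpha_i$. We get $\omega^{\theta-\alpha_i}\cdot1+\Delta(1)=\omega^\theta\cdot1$, that is,
\begin{equation}\label{one}
\Delta(1)=\omega_i\cdot1 .
\end{equation}
If $\theta=\alpha_i$, then $B_i=\BA^1\times X_i$. By parity vanishing, $\IC(X_i)$ lies in $\pD{-2}$ off the open orbit. So $\Delta$ is determined by its restriction to that orbit, where it is multiplication by $\Delta(1)$. Thus $\Delta=\omega_i$ in this case.

For general $\theta$, forget the $\BC^*$-equivariance. Let $B'\subset B_i$ be the open subset where $|z-3|<1$ and $\pi(p')$ lies in the unit disc. The direct image of $R\mathcal Hom(\IC(B_i),\IC(B_i))$ on $\BA^1\times\tU^{\theta-\alpha_i}$ is constant along $\BA^1$ and equivariant under dilations. So restriction to $B'$ is bijective on $\Ext^2$. On $B'$ both $\Delta$ and $\omega_i$ come from the case $\theta=\alpha_i$, by (U2), so they agree. By the Gysin sequence, the kernel of forgetting $\BC^*$ on $\Ext^2$ is $\hbar\Ext^0=\BC\hbar$. Therefore $\Delta-\omega_i\in\BC\hbar$, and it is zero by \eqref{one}.
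\end{proof}

\subsection{Root vectors}\label{roots}
Consider a family of morphisms $E^\theta:\IC^\theta\to V\star\IC^{\theta-\beta}[1]$, $\theta\in\Theta$. By adjunction, $E^\theta$ is a morphism on $D_\beta$ from the pullback of $\IC^\theta[-1]$ to $\sH_V\IC^{\theta-\beta}$. By Lemma~\ref{est}(a,c) it is determined by its restriction to the disjoint locus. Call the family {\em local} if this restriction is $E^\beta\boxtimes\on{id}$, in terms of (U2). A local family is then compatible with all the factorization isomorphisms. The families $E_i$ are local.

Let $E$ and $E'$ be local families for $V$ and $V'$. Their commutator
$$
(V\star E')E-\tau(V'\star E)E'
$$
is a morphism from the pullback of $\IC^\theta$ to $\CG[2]$, on the support of $\CG=\sH_V\sH_{V'}\IC$. Off the diagonal $z=z'$ the source lies in $\pD{-2}$, by Lemma~\ref{est}(a). So there the commutator is determined by its restriction to the disjoint locus, and that restriction is zero by locality. Moreover, off the diagonal there are no nonzero morphisms to $\CG[1]$. Hence the commutator factors uniquely through the $!$-restriction of $\CG[2]$ to the diagonal, which is $\sH_{V\otimes V'}\IC[1]$.

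We obtain a family $E''$ for $V\otimes V'$, and it is local by uniqueness. The Gysin map of the diagonal $\BA^1\subset\BA^2$ is multiplication by $\hbar$, so on $H$ the commutator of $E$ and $E'$ equals $\hbar E''$.

By induction, every iterated commutator of $n$ operators $E_i$, divided by $\hbar^{n-1}$, is induced on $H$ by a morphism $\IC^\theta\to V\star\IC^{\theta-\beta}[1]$. In the Verdier dual argument the Gysin map is replaced by restriction to the diagonal. It shows that every iterated commutator of the $F_i$ is induced on $H$ by a morphism $V\star\IC^{\theta-\beta}\to\IC^\theta[1]$.

Now put
$$
\sN_c=\bigoplus_\theta\Wh\otimes_ZH_c(\IC^\theta)\ \subset\ \sN=\bigoplus_\theta\Wh\otimes_ZH(\IC^\theta).
$$
By \eqref{kw} and \eqref{lh} we have $\fl$-linear maps $E_i:\sN\to V_i\otimes\sN$ and $F_i:V_i\otimes\sN\to\sN$. For dual bases $y_k\in V_i$, $y^k\in V_i^*$, define operators on $\sN$ by
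$$
E_i(m)=\sum y_k\otimes y^km,\qquad y_km=-\hbar F_i(y_k\otimes m).
$$

\begin{Prop}\label{enhanced}
These operators extend to an action of $U_\hbar(\fg)$ on $\sN$, and the inclusion $\sN_c\subset\sN$ is isomorphic to $N\to N^\vee$.
\end{Prop}

\begin{proof}
By \eqref{casimir}, $\omega_i$ acts on $V_i\otimes\sN$ by $\Omega$. Invariance of the form gives $\Omega(y\otimes m)=-\sum y_k\otimes[y^k,y]m$. So Proposition~\ref{rel} says that $xy-yx=\hbar[x,y]$ on $\sN$ for $x\in V_i^*$ and $y\in V_j$.

Extend scalars to $\BK$ on the right. The eigenvalues of the left action of $\sfc$ on the component of $N_\BK$ of charge $\theta\neq0$ have the form $\sfc(a+\hbar\nu)$ with $\nu\neq0$, so they differ from $\sfc(a)$. The Casimir operator of $\fg$ then shows that this component has no $\fu$-invariant vectors.

Take the subspace of $\sN_\BK$ generated by the charge $0$ part, and divide it by the largest stable graded subspace with trivial charge $0$ part. The result, with its operators, is determined by the relations just proved and by the $\fl$-module $\Wh_\BK$. By the previous paragraph it is $N_\BK$. By \eqref{betti}, in each charge $\sN_\BK$ and $N_\BK$ have spaces of Whittaker vectors of the same dimension. So Kostant's equivalence gives $\sN_\BK=N_\BK$.

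By Section~\ref{roots}, the whole of $\fu$ and of $\hbar^{-1}\fu_-$ preserves $\sN$, and $\fu_-$ preserves $\sN_c$. We get injections $N\to\sN_c$ and $\sN\to N^\vee$. They preserve charge and degree, so they are bijective by \eqref{betti}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{prmain}
We first lift the BRST complex to $\CU^\theta$. Put $\CF^\theta=r_*\IC^\theta$. Choose a homogeneous right $Z$-basis $\{w\}$, containing $v$, of the charge $0$ part $C_0=\Wh\otimes\Lambda(\fn\cap\fl)^*$. Let $\mu=c_1\cdots c_n$ run over the nonzero ordered monomials in the ghost and neutral creators. Let $\CC^\theta$ be the direct sum, over all $w$ and $\mu$, of the complexes
$$
\on{add}_*\big(\BC_{\BA^n}\boxtimes\CF^{\theta-\beta_1-\dots-\beta_n}\big),
$$
shifted by the degree of $\hbar^{-n}w\mu$. Here $\beta_k$ is the charge of $c_k$, and $\on{add}$ adds a defect $\beta_k$ at the $k$-th coordinate of $\BA^n$. Since $H_c(\BA^n)=\hbar^nH(\BA^n)$, Proposition~\ref{enhanced} gives
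$$
H_c(\CC^\theta)=C_\theta\ \subset\ H(\CC^\theta)=C^\vee_\theta .
$$

{\em The operators $d$ and $s$ are induced by endomorphisms of $\CC^\theta$ of degree $0$.} We check this for each term. The operators of charge $0$ act on the index $w$ by matrices with entries in $Z$. These entries act on $\CF$ by the left action, that is, by cup product. This covers the terms in which all factors have charge $0$. Up to one factor of charge $0$, every other term is $\hbar^{-1}$ times one of the following.
\begin{itemize}
\item A creator and an annihilator of $\sF$. This changes the label of one coordinate of $\BA^n$ and keeps its charge.
\item A creator of $\sF$ and an element of $\fu$. By Sections~\ref{hecke} and~\ref{roots}, the matrix entries of the latter are induced by morphisms $\CF^{\gamma}\to\on{add}_*(\BC_{\BA^1}\boxtimes\CF^{\gamma-\beta})$. The new coordinate is labelled by the creator.
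\item An element $y\in\fu_-$ and an annihilator of $\sF$. The entries of $y/\hbar$ are induced by morphisms in the opposite direction, which absorb one coordinate.
\item One creator and two annihilators of $\sF$. This is a numerical multiple of the restriction to a diagonal $\BA^1\subset\BA^2$.
\item Two creators and one annihilator of $\sF$. In the basis $\hbar^{-n}\mu$ the entries are numerical multiples of $\hbar$, that is, of the Gysin map of a diagonal.
\end{itemize}
Fix such lifts; we need no relations between them. They give a lift of $\Box$. Each summand of $\CC^\theta$ is mapped into finitely many others.

Call a morphism $\iota:\IC(\CU^\theta)\to\CC^\theta$ of degree $0$ {\em admissible} if over $\Bun^\theta$ it is the identity onto the summand with $w=v$, $\mu=1$. By the decomposition theorem for $r$, admissible morphisms exist, and there is a morphism $\varpi:\CC^\theta\to\IC(\CU^\theta)$ which over $\Bun^\theta$ is the projection to that summand. Since $\on{End}\IC(\CU^\theta)=\BC$, we have
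\begin{equation}\label{split}
\varpi\iota=\on{id}\quad\text{for every admissible }\iota .
\end{equation}
Over $\Bun^\theta$ the summands with $\mu\neq1$ vanish, and the remaining terms of $d$ and $s$ kill $v$. So if $\iota$ is admissible and $g$ is a polynomial with $g(0)=1$, then $g(\Box)\iota$ is admissible.

The images of $\bH^\theta_c$ and $\bH^\theta$ under $\iota$ are finitely generated over $Z$, so we can choose $g$ with $g(\Box)=\on{pr}$ on both. By \eqref{harmonic} and \eqref{split}, the maps
\begin{equation}\label{iso}
\on{pr}\circ\,\iota:\ \bH_c^\theta\to\bM_\theta,\qquad\on{pr}\circ\,\iota:\ \bH^\theta\to\bM^\vee_\theta
\end{equation}
have the left inverse $\varpi$. By (U4) and Lemma~\ref{pbw}, all four modules are free of rank $\dim\Sym(\fu^f_-)_\theta$. So the maps \eqref{iso} are isomorphisms, and (a) holds by construction.

Their inverse is $\varpi$, so they do not depend on $\iota$. This gives a characterization which does not involve $s$: {\em there are admissible morphisms whose action on cohomology takes values in the cocycles of $d$, and every one of them induces the isomorphisms} \eqref{iso}.

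To prove (b), regard all the $\CC^\theta$ as complexes on one large Uhlenbeck space. A creator acts by the Gysin map of $\{0\}\subset\BA^1$, followed, if it lies in $\fu_-$, by a morphism of Section~\ref{roots}. Dually, an annihilator of negative charge acts by restricting a coordinate to $0$. So every generator of $\CA$ is induced by a morphism of complexes. On a given charge, $W(x)$ is a finite sum of products of generators. It acts on the intersection cohomology by $\varpi\circ\on{pr}\circ\,W(x)\circ\on{pr}\circ\,\iota$, and here each $\on{pr}$ may be replaced by a polynomial in $\Box$. This proves (b).

We turn to (c). All annihilators of negative charge have negative degree, except the $e_i$, $i\notin J$, which have degree $0$; note that $e_i\notin\fn$. So $C^\vee_\theta$ has no negative degrees, and its degree $0$ part is the line spanned by $v\otimes1$, which has order $-\sum\theta_i$. This vector represents $1^\theta$, and it is killed by every $W(x)$ of negative degree. The operator $W(e_i)-e_i$ has order $\geq2$ and degree $0$, so it kills this vector too. Finally $e_i(v\otimes1)=v\otimes1$, because $E_i(1)=1$. This proves the first half of (c).

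Let $x\in\fu_-^f$. The functional $m\mapsto\int W(x)m$ is the pairing with a class in $\bH^\theta$. By the dimension formula of (U1), this class has the degree of a vector of $\fu$ with the same $h$-weight as $x$ and the opposite charge. That degree is negative unless $x$ is proportional to some $f_i'$, and then it is $0$. So the functional is zero in the first case and a numerical multiple of $\int$ in the second. We compute the multiple modulo the augmentation ideal $Z_+$.

The quotient of $N$ by $\hbar$ and the $\bar x$, $x\in\fl$, is $\Sym(\fu_-)=\bigoplus\IH_c^\bullet(\tU^\theta)$. On it $V_i=\IH^\bullet(X_i)$ acts by $-m_i$ times the direct image from the fiber of $B_i$ over $z=0$. So we can scale $f_i'$ so that it takes the class of a point to the class of a point, for all $\theta$. Now $C/\hbar C$ is the free supercommutative algebra on $\fu_-^f\oplus\fl^f\oplus\sV$. Let $\psi$ be its character which is $1$ on the $f_i'$ and $0$ on the other homogeneous generators. Every term of $d$ and $s$ begins with an element of $\sV$ and ends with an annihilator divided by $\hbar$. So $\psi d=\psi s=0$, and hence $\psi\circ\on{pr}\circ\,\iota=\psi\iota=\int$ modulo $Z_+$. On $C/\hbar C$ the operator $W(f'_i)$ is multiplication by an element of charge $\alpha_i$ with linear term $f_i'$. Thus $\psi W(f_i')=\psi$, and the multiple is $1$.

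Theorem~\ref{main} is proved.

\section{Irreducible modules}\label{simple}

\subsection{Specialization}
Let $\xi\in\ft\times\BC$ with $\hbar(\xi)\neq0$. The fiber $\bM(\xi)$ is a twisted Verma module over the $W$-algebra of $(\fs,f)$. By Lemma~\ref{pbw}(a), every highest weight and every level, the critical one included, is obtained in this way. By Lemma~\ref{pbw}(b,c), the image $\mathbf L(\xi)$ of $\bM(\xi)\to\bM^\vee(\xi)$ is the unique irreducible graded quotient of $\bM(\xi)$.

Restrict $\bM\to\bM^\vee$ to the line $\xi+t\eta$, where $\eta$ is any contracting cocharacter as in Section~\ref{spaces}. The order of vanishing at $t=0$ defines the {\em Jantzen filtration} of $\bM(\xi)$. We denote its layers by $\bM^k(\xi)$, $k\geq0$, so that $\bM^0(\xi)=\mathbf L(\xi)$.

Let $A\subset T\times\BC^*$ be the smallest subtorus whose Lie algebra contains $\xi$. Let $\sR_\xi$ be the hyperbolic restriction from $\CU^\theta$ to $(\CU^\theta)^A$ along a generic cocharacter of $A$. By Braden's theorem \cite{Br}, $\sR_\xi\IC(\CU^\theta)$ is pure, so it is a direct sum of shifts of simple perverse sheaves. Let $\CP^\theta_\xi$ be the sum of its perverse cohomology sheaves. The idea of studying highest weight modules through such fixed loci comes from \cite{Na} and \cite{BFN2}.

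\begin{Thm}
For all $\xi$, $\theta$ and $k$, the dimension of $\bM^k(\xi)_\theta$ equals that of the stalk $\mathcal H^{-k}(\CP^\theta_\xi)_o$. In particular, it does not depend on $\eta$, and $\dim\mathbf L(\xi)_\theta$ is the multiplicity of the skyscraper sheaf at $o$ in $\CP_\xi^\theta$.
\end{Thm}

\begin{proof}
By Theorem~\ref{main}(a), we have to find the elementary divisors at $t=0$ of $\bH_c^\theta\to\bH^\theta$ along the line $\xi+t\eta$. Both modules are free, so we may work equivariantly for $A\times\BC^*$, where $\BC^*$ acts through $\eta$. Let $i$ be the embedding of the fixed locus of $A$. By the localization theorem, the morphisms
$$
\IC(\CU^\theta)\longrightarrow i_*i^*\IC(\CU^\theta)\longleftarrow i_*\sR_\xi\IC(\CU^\theta)
$$
induce isomorphisms near $(\xi,0)$ on equivariant cohomology, with or without compact support.

It is therefore enough to consider the map $H_c(\CP)\to H(\CP)$ for a simple summand $\CP$ of $\CP^\theta_\xi$. The torus $A$ acts trivially on the support, so only the $\BC^*$-equivariance matters. If $\CP$ is the skyscraper sheaf at $o$, the map is an isomorphism. Otherwise the support of $\CP$ is a cone of positive dimension. The hard Lefschetz theorem on its projectivization shows \cite[Section 14]{BL} that the map is injective, with cokernel
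$$
\bigoplus_{k>0}\mathcal H^{-k}(\CP)_o\otimes\BC[t]/t^k .
$$
Summing over $\CP$ gives the result.
\end{proof}

\begin{thebibliography}{BBFGK}

\bibitem[AGT]{AGT} L.~Alday, D.~Gaiotto, Y.~Tachikawa, {\em Liouville correlation functions from four-dimensional gauge theories}, Lett. Math. Phys. {\bf 91} (2010), 167--197.

\bibitem[BBFGK]{BBFGK} G.~Barthel, J.-P.~Brasselet, K.-H.~Fieseler, O.~Gabber, L.~Kaup, {\em Rel\`evement de cycles alg\'ebriques et homomorphismes associ\'es en homologie d'intersection}, Ann. of Math. {\bf 141} (1995), 147--179.

\bibitem[BL]{BL} J.~Bernstein, V.~Lunts, {\em Equivariant sheaves and functors}, Lecture Notes in Math. {\bf 1578}, Springer, 1994.

\bibitem[BeF]{BeF} R.~Bezrukavnikov, M.~Finkelberg, {\em Equivariant Satake category and Kostant-Whittaker reduction}, Moscow Math. J. {\bf 8} (2008), 39--72.

\bibitem[Br]{Br} T.~Braden, {\em Hyperbolic localization of intersection cohomology}, Transform. Groups {\bf 8} (2003), 209--216.

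\bibitem[B]{B} A.~Braverman, {\em Instanton counting via affine Lie algebras I}, CRM Proc. Lecture Notes {\bf 38} (2004), 113--132.

\bibitem[BFFR]{BFFR} A.~Braverman, B.~Feigin, M.~Finkelberg, L.~Rybnikov, {\em A finite analog of the AGT relation I: finite $W$-algebras and quasimaps' spaces}, Comm. Math. Phys. {\bf 308} (2011), 457--478.

\bibitem[BF]{BF} A.~Braverman, M.~Finkelberg, {\em Dynamical Weyl groups and equivariant cohomology of transversal slices on affine Grassmannians}, Math. Res. Lett. {\bf 18} (2011); arXiv:1010.2135.

\bibitem[BFG]{BFG} A.~Braverman, M.~Finkelberg, D.~Gaitsgory, {\em Uhlenbeck spaces via affine Lie algebras}, Progr. Math. {\bf 244} (2006), 17--135; arXiv:math/0301176.

\bibitem[BFN1]{BFN} A.~Braverman, M.~Finkelberg, H.~Nakajima, {\em Instanton moduli spaces and $W$-algebras}, Ast\'erisque {\bf 385} (2016).

\bibitem[BFN2]{BFN2} A.~Braverman, M.~Finkelberg, H.~Nakajima, {\em Kazhdan-Lusztig conjecture via zastava spaces}, J. Reine Angew. Math. {\bf 787} (2022).

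\bibitem[BGK]{BGK} J.~Brundan, S.~Goodwin, A.~Kleshchev, {\em Highest weight theory for finite $W$-algebras}, Int. Math. Res. Not. (2008), no.~15.

\bibitem[CDM]{CDM} T.~Creutzig, D.-E.~Diaconescu, M.~Ma, {\em Affine Laumon spaces and iterated $W$-algebras}, arXiv:2206.01600.

\bibitem[FFKM]{FFKM} B.~Feigin, M.~Finkelberg, A.~Kuznetsov, I.~Mirkovi\'c, {\em Semi-infinite flags II}, Amer. Math. Soc. Transl. Ser.~2, {\bf 194} (1999), 113--148.

\bibitem[GR]{GR} V.~Ginzburg, S.~Riche, {\em Differential operators on $G/U$ and the affine Grassmannian}, J. Inst. Math. Jussieu {\bf 14} (2015), 493--575.

\bibitem[KRW]{KRW} V.~Kac, S.-S.~Roan, M.~Wakimoto, {\em Quantum reduction for affine superalgebras}, Comm. Math. Phys. {\bf 241} (2003), 307--342.

\bibitem[KW1]{KW1} V.~Kac, M.~Wakimoto, {\em Quantum reduction and representation theory of superconformal algebras}, Adv. Math. {\bf 185} (2004), 400--458.

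\bibitem[KW2]{KW2} V.~Kac, M.~Wakimoto, {\em Quantum reduction in the twisted case}, Progr. Math. {\bf 237} (2005), 89--131.

\bibitem[KT]{KT} H.~Kanno, Y.~Tachikawa, {\em Instanton counting with a surface operator and the chain-saw quiver}, JHEP {\bf 06} (2011), 119.

\bibitem[KMST]{KMST} C.~Keller, N.~Mekareeya, J.~Song, Y.~Tachikawa, {\em The ABCDEFG of instantons and $W$-algebras}, JHEP {\bf 03} (2012), 045.

\bibitem[Ko]{Ko} B.~Kostant, {\em On Whittaker vectors and representation theory}, Invent. Math. {\bf 48} (1978), 101--184.

\bibitem[Lo]{Lo} I.~Losev, {\em On the structure of the category $\mathcal O$ for $W$-algebras}, arXiv:0812.1584.

\bibitem[MO]{MO} D.~Maulik, A.~Okounkov, {\em Quantum groups and quantum cohomology}, Ast\'erisque {\bf 408} (2019).

\bibitem[Na]{Na} H.~Nakajima, {\em Handsaw quiver varieties and finite $W$-algebras}, arXiv:1107.5073.

\bibitem[Ne]{Ne} A.~Negu\c t, {\em Toward AGT for parabolic sheaves}, arXiv:1911.02963.

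\bibitem[SV]{SV} O.~Schiffmann, E.~Vasserot, {\em Cherednik algebras, $W$-algebras and the equivariant cohomology of the moduli space of instantons on $\BA^2$}, Publ. Math. IH\'ES {\bf 118} (2013), 213--342.

\end{thebibliography}

\end{document}
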